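\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\newcommand{\bQ}{\mathbf Q}\newcommand{\bC}{\mathbf C}\newcommand{\bZ}{\mathbf Z}\newcommand{\bF}{\mathbf F}
\newcommand{\fa}{\mathfrak a}\newcommand{\fm}{\mathfrak m}\newcommand{\ft}{\mathfrak t}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cM}{\mathcal M}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\title{On nonnegative curvature and the absence of double souls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

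\begin{abstract}
Grove's Double Soul Conjecture predicts that a closed simply connected manifold of nonnegative sectional curvature is the union of two disk bundles. We give a cohomological obstruction to such a decomposition: under suitable hypotheses, one of the defining relations of the rational cohomology ring must split in one of two explicit ways. We then compute the relations of the $128$-dimensional symmetric space $E_8/\mathrm{Ss}(16)$ and show that none of them splits. This space and all of its powers are therefore counterexamples to the conjecture.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}

We are interested in three conditions on a closed simply connected smooth manifold $M$.
\begin{enumerate}
\item $M$ carries a cohomogeneity one action of a compact Lie group.
\item $M$ is a double disk bundle.
\item $M$ carries a metric of nonnegative sectional curvature.
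\end{enumerate}

Condition (2) asks that $M$ be obtained by gluing two linear disk bundles over closed manifolds along their boundaries. By Mostert's theorem \cite{Mo} it follows from (1). It does not imply (3): the product of $S^2$ with any closed manifold satisfies (2), whereas Gromov \cite{Gro} bounded the Betti numbers of manifolds satisfying (3).

Condition (3) is nevertheless closely tied to (2). By the soul theorem of Cheeger and Gromoll \cite{CG}, a complete open manifold of nonnegative curvature is a vector bundle over a closed one. Gluing two disk bundles is also a principal source of closed examples, as in the work of Cheeger \cite{Ch} and of Grove and Ziller \cite{GZ}. Grove \cite{Gr} asked whether (3) always implies (2), and this assertion is known as the \emph{Double Soul Conjecture}.

DeVito, Galaz-Garc\'ia and Kerin \cite{DGK} studied the conjecture systematically and verified it for many of the known examples. DeVito \cite{D} showed that it fails, already for flat manifolds, if simple connectivity is dropped. To our knowledge the conjecture itself has remained open. We disprove it.

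Suppose that $H^*(M;\bQ)=P/\fa$, where $P$ is a polynomial ring on generators of positive even degree, $\fm\subset P$ is the ideal they generate, and $\fa\subset\fm^2$.

\begin{definition}\label{def:split}
A \emph{minimal relation} is a homogeneous element $f\in\fa\setminus\fm\fa$. It \emph{splits} if
\[
f=UV\qquad\text{or}\qquad f=AA'-UU'Q,
\]
where all letters denote homogeneous elements of $\fm$, with $|A|=|A'|$ and $|U|=|U'|$.
\end{definition}

\begin{theorem}\label{thm:obs}
Let $M$ be a closed simply connected manifold with odd Euler characteristic. Assume that $H^*(M;\bQ)$ is a complete intersection whose generators have degrees divisible by $4$ and at least $8$. If $M$ is a double disk bundle, then some minimal relation of $H^*(M;\bQ)$ splits.
\end{theorem}

\begin{example}
The Cayley plane is the union of a disk and a disk bundle over $S^8$. Its rational cohomology is $\bQ[u]/(u^3)$, and the relation splits as $u\cdot u^2$.
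\end{example}

Let $X=E_8/\mathrm{Ss}(16)$ be the compact symmetric space of type EVIII. Here $\mathrm{Ss}(16)\cong \mathrm{Spin}(16)/(\bZ/2)$ is the connected maximal rank subgroup of type $D_8$. The manifold $X$ is simply connected, has dimension $128$ and Euler characteristic $135$, and has nonnegative sectional curvature.

\begin{theorem}\label{thm:nosplit}
No minimal relation of $H^*(X;\bQ)$ splits.
\end{theorem}

\begin{corollary}\label{cor:main}
Let $k\geq1$. No closed simply connected manifold with the rational cohomology ring of $X^k$ is a double disk bundle. In particular, the Double Soul Conjecture is false in every dimension $128k$.
\end{corollary}

Kollross's classification \cite{Ko} shows that $X$ has no cohomogeneity one action by isometries of its symmetric metric. Corollary \ref{cor:main} excludes all smooth cohomogeneity one actions, and for every smooth structure. It also shows that every Morse--Bott function on $X$ has a critical value other than its maximum and its minimum.

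\begin{question}
What is the least dimension of a counterexample? Is there one of positive curvature?
\end{question}

\subsection{Relations from pushouts}

The general idea of seeking a cohomological obstruction comes from the work of \'Alvarez-Gavela, Large and Ward \cite{AGLW} on a different decomposition problem. They show that an arboreal skeleton of a Weinstein manifold produces a cover by two open sets carrying compatible tangential data. The classifying map then factors through a homotopy pushout. This forces a relation of prescribed shape between characteristic classes, which explicit examples violate.

A double disk bundle is also a two-set cover with tangential data, namely the normal bundles of the two cores. Suppose these are oriented, of ranks $k_\pm$. Collapsing the common boundary maps $M$ to the pushout $M\mathrm{SO}(k_-)\vee M\mathrm{SO}(k_+)$, so the two Thom classes satisfy $U_-U_+=0$. On the other hand, the rational cohomology of $X$ is generated by characteristic classes of its isotropy bundle, and the relations among them are the invariants of the Weyl group of $E_8$. We compare the two kinds of relation.

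Unlike the classes in \cite{AGLW}, the Thom classes are not known in advance and might both vanish. The equation $U_-U_+=0$ is therefore no obstruction by itself. The content of Theorem \ref{thm:obs} is that the relation produced by the pushout is \emph{minimal}. The second form in Definition \ref{def:split} arises when one of the ranks is odd.

\subsection{Structure of the article}

Section \ref{sec:ddb} proves Theorem \ref{thm:obs}. Section \ref{sec:ring} derives an explicit presentation of the cohomology of $X$. Section \ref{sec:rel} examines its four relations and proves Theorem \ref{thm:nosplit} and Corollary \ref{cor:main}.

\subsection{Acknowledgement of sources}

Section \ref{sec:ddb} rests on the analysis of double mapping cylinders by Grove and Halperin \cite{GH}, which is also the main tool of \cite{DGK}. Its last step uses exact pairs of zero divisors, a standard notion in commutative algebra; see \cite{AHS}. The matrix in Section \ref{sec:ring} was suggested by the classical correspondence between symmetric determinants and theta characteristics \cite{Be}, although the proof does not use that correspondence.

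\section{Double disk bundles}\label{sec:ddb}

\subsection{Definitions}

A closed manifold $M$ is a \emph{double disk bundle} if $M=D_-\cup_LD_+$, where $D_\pm$ are linear disk bundles of positive rank over closed manifolds $B_\pm$ and $L=\partial D_-=\partial D_+$. We allow $B_\pm$ to be disconnected. The following standard reduction removes this possibility.

\begin{lemma}\label{lem:conn}
If $M$ is a simply connected double disk bundle, then the decomposition may be chosen with $B_\pm$ connected and of codimension $k_\pm\geq2$.
\end{lemma}

\begin{proof}
Form the graph with a vertex for each component of $D_\pm$ and an edge for each component of $L$. It is a tree because $M$ is simply connected. A component of $D_\pm$ with disconnected boundary is a product with an interval. Thus the graph is a segment whose interior vertices are collars, and we absorb these into one end. Each end has connected boundary. If it had rank one, its core would be a one-sided hypersurface, which a simply connected manifold does not contain.
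\end{proof}

Fix such a decomposition. Put $\ell_\pm=k_\pm-1$, and let $F$ be the homotopy fiber of $L\to M$. We use the following two cases of the classification of Grove and Halperin.

\begin{theorem}[\cite{GH}]\label{thm:GH}
Let $M$ be simply connected.
\begin{enumerate}
\item If $\ell_\pm\geq2$ and at least one of them is odd, then $F$ has the rational homotopy type of $S^{\ell_-}\times S^{\ell_+}\times\Omega S^{\ell_-+\ell_++1}$.
\item If $\ell_-=\ell_+=1$, then $F$ has the rational cohomology ring of one of
\[
S^1\times S^1\times\Omega S^3,\qquad S^1\times S^3\times\Omega S^5,\qquad S^3\times S^3\times\Omega S^7.
\]
\end{enumerate}
\end{theorem}

\subsection{Cores of codimension two}

For the rest of this section $M$ satisfies the hypotheses of Theorem \ref{thm:obs} and is a double disk bundle. Write $H=H^*(M;\bQ)=P/\fa$. The dimension of $M$ is divisible by $4$, so $\chi(L)=0$ and
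\begin{equation}\label{eq:chi}
\chi(M)=\chi(B_-)+\chi(B_+).
\end{equation}

\begin{lemma}\label{lem:codim}
We have $k_\pm\geq3$.
\end{lemma}

\begin{proof}
Suppose first that $k_-=k_+=2$. Since $H^j=0$ for $0<j<8$, the Serre spectral sequence shows that $H^j(L;\bQ)\to H^j(F;\bQ)$ is onto for $j\leq6$. By Theorem \ref{thm:GH}(2), $H^*(F;\bQ)$ is infinite dimensional and generated in degrees at most $6$. This contradicts the compactness of $L$.

Suppose next that $k_+=2$ and $k_-\geq3$. Then $B_+\simeq M\setminus B_-$ is simply connected. It is thus orientable of dimension $2$ mod $4$, so $\chi(B_+)$ is even. The Euler class of its normal bundle is restricted from $H^2(M;\bZ)=0$. Hence $L\cong B_+\times S^1$ and $\pi_1(B_-)=\pi_1(L)=\bZ$.

The universal cover $\widetilde L\simeq B_+$ is a sphere bundle over $\widetilde B_-$. The Gysin sequence shows inductively that every $H_j(\widetilde B_-;\bQ)$ is finite dimensional. The Wang sequence of the infinite cyclic cover now gives $\chi(B_-)=0$. By \eqref{eq:chi}, $\chi(M)$ is even, a contradiction. The case $k_-=2$, $k_+\geq3$ is symmetric.
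\end{proof}

Consequently $L$ and $B_\pm$ are simply connected. By \eqref{eq:chi} one core has even dimension, and we label the cores so that $k_-$ is even.

\subsection{A model for the even-dimensional core}

We use Sullivan models as in \cite{FHT}.

\begin{proposition}\label{prop:exact}
There are an $H$-algebra $H'$ and homogeneous elements $\xi,\xi'\in H'$ of positive degree such that
\begin{equation}\label{eq:exact}
\operatorname{Ann}(\xi)=(\xi'),\qquad \operatorname{Ann}(\xi')=(\xi).
\end{equation}
Moreover, either $H'=H$, or $H'=H[\sigma]/(\sigma^2-Q)$ with $Q\in H$ and $0<|\sigma|<|\xi|=|\xi'|$.
\end{proposition}

\begin{proof}
Let $F_-$ be the homotopy fiber of $B_-\to M$. It is simply connected because $k_+\geq3$. The map $F\to F_-$ is the pullback of the odd sphere bundle $L\to B_-$. The Euler class of that bundle is the restriction of the Thom class of $B_-$ in $H^*(M)$, so it vanishes on $F_-$. Hence $F$ has the rational homotopy type of $F_-\times S^{\ell_-}$. Theorem \ref{thm:GH}(1) then gives the degrees of the generators of the minimal model $\Lambda W$ of $F_-$.

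Since $H$ is a complete intersection, $M$ is formal. Therefore $B_-$ has a model $(H\otimes\Lambda W,D)$ which reduces to $\Lambda W$ modulo $H^{>0}$.

If $\ell_+$ is odd, then $W$ has a basis $c,w$ in degrees $\ell_+$ and $\ell_-+\ell_+$. For degree reasons $Dc=\xi$ and $Dw=\xi'c$ with $\xi,\xi'\in H$. We put $H'=H$.

If $\ell_+$ is even, then $W$ has a basis $\sigma,\sigma',c,w$ in degrees
\[
\ell_+,\qquad 2\ell_+-1,\qquad \ell_-+\ell_+,\qquad 2(\ell_-+\ell_+).
\]
For degree reasons $D\sigma=0$ and $D\sigma',Dc\in H[\sigma]$. The class $\sigma^2$ vanishes in $H^*(F;\bQ)$, and hence in $H^*(F_-;\bQ)$. After a linear change of the odd generators, $D\sigma'$ is therefore a monic quadratic polynomial in $\sigma$. Completing the square, we may assume $D\sigma'=\sigma^2-Q$. Dividing by the acyclic ideal $(\sigma',\sigma^2-Q)$ gives a model $H'\otimes\Lambda(c,w)$ with $H'=H[\sigma]/(\sigma^2-Q)$. In it $Dc=\xi$ and $Dw=\xi'c$, where $\xi,\xi'\in H'$ both have degree $\ell_-+\ell_++1$.

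In either case $\xi\xi'=D^2w=0$, and
\[
D(w^j)=j\,\xi'cw^{j-1},\qquad D(cw^j)=\xi w^j.
\]
The cohomology of the model thus contains a copy of $\operatorname{Ann}(\xi)/(\xi')$ and a copy of $\operatorname{Ann}(\xi')/(\xi)$ for every $j\geq1$. Since $B_-$ is compact, both quotients vanish.
\end{proof}

\subsection{A cohomological obstruction}

Let $f_1,\dots,f_r$ be a homogeneous regular sequence generating $\fa$. We need the finiteness theorem for cohomology operators.

\begin{theorem}[\cite{Gu,Ei,AS}]\label{thm:Gu}
Let $N$ be a finitely generated graded $H$-module with minimal free resolution $(K,\partial)$. Lift $K$ to a sequence of free $P$-modules and maps $\widetilde\partial$, and write $\widetilde\partial^2=\sum f_it_i$. The $t_i$ induce commuting operators on $\operatorname{Ext}_H(N,\bQ)=\operatorname{Hom}_H(K,\bQ)$, and this is a finitely generated module over $\bQ[t_1,\dots,t_r]$.
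\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:obs}]
Suppose first that $H'=H[\sigma]/(\sigma^2-Q)$. Write $\xi=A-U\sigma$ and $\xi'=A'+U'\sigma$, and lift $A,A',U,U',Q$ to homogeneous elements of $\fm$. By \eqref{eq:exact},
\[
\cdots\xrightarrow{\ \xi\ }H'\xrightarrow{\ \xi'\ }H'\xrightarrow{\ \xi\ }H'
\]
is an infinite minimal free resolution of $N=H'/(\xi)$ over $H$. It lifts to $P[\sigma]/(\sigma^2-Q)$, where $\widetilde\partial^2$ is multiplication by $f+f'\sigma$ with
\[
f=AA'-UU'Q\in\fa,\qquad f'=AU'-UA'\in\fa.
\]
Suppose that $f\in\fm\fa$. Then we may take $t_i$ to be multiplication by $g_i+g_i'\sigma$ with $g_i\in\fm$. As $\sigma^2=Q\in\fm$, all products $t_it_j$ act by zero on $\operatorname{Ext}_H(N,\bQ)$. Theorem \ref{thm:Gu} would make this space finite dimensional, which it is not. So $f$ is a minimal relation, and it splits.

If $H'=H$, lift $\xi,\xi'$ to $U,V\in\fm$. The same argument shows that $UV$ is a minimal relation.
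\end{proof}

\section{The cohomology of $X$}\label{sec:ring}

Let $\ft$ be a complex Cartan subalgebra of $E_8$, and let $W$ now denote the Weyl group. By Borel's theorem \cite{Bo},
\begin{equation}\label{eq:borel}
H^*(X;\bC)=\bC[\ft]^{W(D_8)}\big/\big(\bC[\ft]^{W}_+\big).
\end{equation}
We say that a class of cohomological degree $4w$, or a polynomial on $\ft$ of degree $2w$, has \emph{weight} $w$. The basic invariants of $W(D_8)$ have weights $1,2,3,4,4,5,6,7$. Those of $W$ have weights $1,4,6,7,9,10,12,15$.

Let $a,b,h,e$ be variables of weights $2,3,4,5$, and put
\begin{align*}
r_9&=he+2b^3+2a^3b,\\
r_{10}&=25e^2-90b^2h-180a^2b^2-9ah^2-30a^3h-24a^5,\\
r_{12}&=h^3+15a^2h^2+40a^4h+29a^6-100a^2be+120ab^2h+310a^3b^2+5b^4,\\
r_{15}&=1227b^5+5340ab^3h+405a^2bh^2+13570a^3b^3+1200a^4bh+715a^6b\\
&\qquad-4350a^2b^2e+110a^5e.
\end{align*}
Let $R=\bQ[a,b,h,e]/(r_9,r_{10},r_{12},r_{15})$. This section proves the following.

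\begin{proposition}\label{prop:ring}
There is a graded isomorphism $\theta:H^*(X;\bC)\to R\otimes\bC$. It takes each homogeneous rational class to a complex multiple of an element of $R$.
\end{proposition}

\subsection{A family of symmetric determinants}

Let $\cA=\bC^8$, with coordinates $c_1$, $c_2$, $c_3$, $c_4$, $c_4'$, $c_5$, $c_6$, $c_7$ weighted by their subscripts. Give $z$ weight $3$ and $x$ weight $5$. Set
\begin{gather*}
q_0=z+c_3,\qquad q_1=c_1z+c_4,\qquad q_2=c_2z+c_5,\\
q_3=z^2+(c_1c_2-\tfrac12c_3)z+c_6,\qquad q_4=c_4'z+c_7,
\end{gather*}
and
\[
\cM(x,z)=\begin{pmatrix}q_0&q_1&q_2+2x\\ q_1&q_2-x&q_3\\ q_2+2x&q_3&q_4\end{pmatrix}.
\]
Then $\det\cM=4x^3-S(z)x+T(z)$, where
\begin{align*}
S&=q_0q_4-4q_1q_3+3q_2^2=S_1z^3+S_4z^2+S_7z+S_{10},\\
T&=q_0q_2q_4+2q_1q_2q_3-q_0q_3^2-q_1^2q_4-q_2^3=-z^5+T_6z^3+T_9z^2+T_{12}z+T_{15}.
\end{align*}
The eight coefficients $S_j,T_j$ define a weighted homogeneous map $\Phi:\cA\to\cB$. Its target $\cB=\bC^8$ is the base of the miniversal deformation of the $E_8$ singularity $4x^3-z^5$.

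\begin{lemma}\label{lem:fiber}
The quotient of $\bC[\cA]$ by the $S_j$ and $T_j$ is $R\otimes\bC$. This algebra is finite dimensional, so $\Phi$ is finite.
\end{lemma}

\begin{proof}
We have $S_1=-4c_1$. Modulo $c_1$,
\begin{gather*}
S_4=c_4'-4c_4+3c_2^2,\qquad S_7=c_7+c_3c_4'+2c_3c_4+6c_2c_5,\\
T_6=-2c_6+c_2c_4'+2c_2c_4+\tfrac34c_3^2-c_2^3.
\end{gather*}
These eliminate $c_1,c_4',c_7,c_6$. In the remaining variables substitute
\[
c_2=a,\qquad c_3=-4b,\qquad c_4=h+2a^2,\qquad c_5=\tfrac{10}3e-4ab.
\]
This gives
\begin{gather*}
q_0=z-4b,\qquad q_1=h+2a^2,\qquad q_2=az+\tfrac{10}3e-4ab,\\
q_3=z^2+2bz+3ah+4a^3+6b^2,\qquad q_4=(4h+5a^2)z+24bh+60a^2b-20ae.
\end{gather*}
Expanding $S$ and $T$, we find
\begin{gather*}
T_9=20r_9,\qquad S_{10}=\tfrac43r_{10},\qquad T_{12}=-4r_{12}-4ar_{10}+40br_9,\\
T_{15}=\tfrac89r_{15}-24br_{12}+\tfrac8{27}(54ab-5e)r_{10}+\tfrac{40}9(23a^3+6ah-93b^2)r_9.
\end{gather*}
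This proves the first assertion.

For the second, put $E=5e$. The polynomials $5r_9,r_{10},r_{12},r_{15}$ have integer coefficients in $a,b,h,E$, and modulo $5$ they become
\[
hE,\qquad E^2+ah^2+a^5,\qquad h^3-a^6,\qquad 2b^5+2a^5E.
\]
Consider a common zero over $\overline\bF_5$. If $h=0$, then $a=E=b=0$. If $h\neq0$, then $E=0$ and $a\neq0$, so $h^2=-a^4$ and $h^3=a^6$. These two equations give incompatible values for $h^6$. So there is no nonzero common zero in characteristic $5$. By properness of weighted projective space there is none in characteristic $0$.
\end{proof}

\subsection{Identification with the Weyl group quotient}

Let $\Delta\subset\cB$ be the discriminant, which consists of the singular curves. By the theorem of Brieskorn and Arnold \cite{Br,Ar}, there is a graded isomorphism $\cB\cong\ft/W$ taking $\Delta$ to the image of the reflecting hyperplanes. Recall also that a general point of $\Delta$ corresponds to a curve whose only singularity is one node. Near such a point, the critical value of $4x^3-Sx+T$ at the critical point near the node is a local equation for $\Delta$.

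\begin{lemma}\label{lem:ram}
The map $\Phi$ is unramified over $\cB\setminus\Delta$, and its ramification index along any divisor is at most $2$.
\end{lemma}

\begin{proof}
Write $\cM(x,z)=G(x+Y(z))$, where $G=\partial\cM/\partial x$. Then $Y(z)$ lies in the five-dimensional space of traceless $G$-self-adjoint operators, on which $q_0,\dots,q_4$ are coordinates. Call such an operator $Y$ \emph{regular} if its minimal polynomial is cubic.

A regular $Y$ commutes only with polynomials in $Y$, which are self-adjoint. So $\eta\mapsto[\eta,Y]$ is injective on the three-dimensional algebra $\mathfrak{so}(G)$. The differentials of $\operatorname{tr}Y^2$ and $\operatorname{tr}Y^3$ are independent at $Y$, so their common kernel is exactly the image of this map.

Suppose that $Y(z)$ is regular for all $z\in\bC$, and let $\dot Y(z)$ represent a vector in $\ker d\Phi$. Then $\dot Y(z)=[\eta(z),Y(z)]$ for a unique holomorphic map $\eta:\bC\to\mathfrak{so}(G)$. As $z\to\infty$, we have $z^{-2}\dot Y(z)\to0$, while $z^{-2}Y(z)$ tends to a nilpotent operator of rank $2$, which is regular. Hence $\eta(z)\to0$. By Liouville's theorem $\eta=0$, so $\dot Y=0$.

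Thus at a ramification point some $Y(z_0)$ is not regular, and $\cM(x_0,z_0)$ has rank at most $1$ for some $x_0$. The curve $\det\cM=0$ is then singular at $(x_0,z_0)$. This proves the first claim.

Now take a general point of a ramification divisor. Since $\Phi$ is finite, it lies over a general point of $\Delta$. So $(x_0,z_0)$ is the unique node, and the rank there is exactly $1$. Taking a Schur complement, we write $\det\cM$ locally as a unit times $\det\cM'$, where $\cM'$ is a symmetric $2\times2$ matrix vanishing at the given point. The determinant is a nondegenerate quadratic form on the three-dimensional space of such matrices. Because the singularity is a node, $(x,z)\mapsto\cM'$ is an immersion at $(x_0,z_0)$.

Varying $x$ and $c_3,c_4,c_5,c_6,c_7$ moves $\cM(x,z_0)$ in every symmetric direction. There is therefore a line in $\cA$ through our point, with parameter $s$, for which $(x,z,s)\mapsto\cM'$ is a local isomorphism. The critical point of $\det\cM$ is then nondegenerate both in $(x,z,s)$ and in $(x,z)$. Its critical value with respect to $(x,z)$ consequently vanishes to order exactly $2$ in $s$. This function is the pullback of a local equation for $\Delta$, so the ramification index is at most $2$.
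\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ring}]
Let $\ft^\circ\subset\ft$ be the complement of the reflecting hyperplanes. Its fundamental group is generated by meridians, which map to squares of meridians of $\Delta$. By Lemma \ref{lem:ram} these act trivially on the fiber of $\Phi$. So over $\cB\setminus\Delta$ the connected covering $\Phi$ is isomorphic to $\ft^\circ/W'$ for a subgroup $W'\subset W$.

Both $\cA$ and $\ft/W'$ are normal and finite over $\cB$, so $\cA\cong\ft/W'$ over $\cB$. The isomorphism is graded, because an action of the connected group $\bC^*$ has at most one lift to a finite cover. Hence $\bC[\ft]^{W'}$ is a polynomial ring with generators of degrees $2,4,6,8,8,10,12,14$.

By the Chevalley--Shephard--Todd theorem, $W'$ is generated by reflections. It is therefore the Weyl group of a root subsystem, and the degrees show that this subsystem has type $D_8$. All such subsystems of $E_8$ are conjugate \cite{Dy}. Now \eqref{eq:borel} and Lemma \ref{lem:fiber} provide $\theta$.

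For the rationality statement, we first determine the graded automorphisms of $R\otimes\bC$. Each has the form
\[
a\mapsto\lambda a,\qquad b\mapsto\mu b,\qquad h\mapsto\nu h+\nu'a^2,\qquad e\mapsto\rho e+\rho'ab,
\]
and preserves the lines spanned by $r_9$ and by $r_{10}$. From $r_9$ we get $\nu'=\rho'=0$ and $\nu\rho=\mu^3=\lambda^3\mu$. The terms $a^3h$ and $a^5$ of $r_{10}$ give $\nu=\lambda^2$. With $t=\mu/\lambda$, the automorphism therefore multiplies weight $w$ by $t^w$.

Let $\tau$ be a field automorphism of $\bC$, acting on both algebras through their rational structures. Then $\tau\theta\tau^{-1}\theta^{-1}$ is a graded $\bC$-linear automorphism, so it preserves every homogeneous line. If $U$ is a homogeneous rational class, the line $\bC\,\theta(U)$ is thus fixed by every $\tau$. It is therefore defined over $\bQ$.
\end{proof}

\section{The four relations}\label{sec:rel}

The isomorphism $\theta$ lifts to the polynomial rings and respects minimal relations and splittings. Up to a nonzero scalar, a minimal relation of $R\otimes\bC$ is one of the $r_w$ plus multiples of the $r_j$ with $j<w$. We repeatedly use the following list of monomials.
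\[
\begin{array}{c|cccccc}
\text{weight}&2&3&4&5&6&7\\ \hline
\text{monomials}&a&b&h,\ a^2&e,\ ab&b^2,\ ah,\ a^3&bh,\ ae,\ a^2b
\end{array}
\]

\subsection{The relations of weights $9$, $10$ and $12$}

\begin{lemma}\label{lem:low}
No minimal relation of weight $9$, $10$ or $12$ splits over $\bC$.
\end{lemma}

\begin{proof}
We first exclude $f=UV$. In $r_9$ the term $he$ forces the weights of the factors to be $\{4,5\}$, while $b^3$ forces $\{3,6\}$. In $r_{10}$ the term $e^2$ forces both weights to be $5$, and then $b^2h$ cannot occur.

In weight $12$ we have $f=r_{12}+\kappa br_9+\kappa'ar_{10}$. The term $h^3$ forces a factor $h-ta^2$, so $f$ vanishes after the substitution $h=ta^2$. The coefficients of $ae^2$, $b^4$ and $a^2be$ give in turn $\kappa'=0$, $\kappa=-5/2$ and $t=-40$. The coefficient of $a^6$ is then $t^3+15t^2+40t+29\neq0$, a contradiction.

Now let $f=AA'-UU'Q$. By the above we may assume that neither summand vanishes. The weight of $f$ is then twice that of $A$, so it is $10$ or $12$.

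If $f=r_{10}$, then $U$ has weight $2$, $3$ or $4$, and $Q$ has weight $6$, $4$ or $2$ respectively. In each case $UU'Q$ is divisible by $a$ or by $b$. So $r_{10}$ would be a multiple of $e^2$ modulo $a$ or modulo $b$, which is false.

If $f$ has weight $12$, the term $h^3$ must come from $UU'Q$. Hence $U,U',Q$ all have weight $4$, and $AA'-UU'Q$ does not involve $e$. But the coefficient of $a^2be$ in $f$ is $-100$.
\end{proof}

\subsection{The relation of weight $15$}

Let $R'=\bQ[a,b,h,e]/(r_9,r_{10},r_{12})$. We use the three relations to rewrite $he$, $e^2$ and $h^3$. Then $R'$ is spanned in weight $15$ by
\begin{equation}\label{eq:basis}
b^5,\quad ab^3h,\quad a^2bh^2,\quad a^4bh,\quad a^2b^2e,\quad a^3b^3,\quad a^5e,\quad a^6b.
\end{equation}
These form a basis, since there are $14$ monomials of weight $15$ and only $6$ monomial multiples of the relations.

\begin{proposition}\label{prop:top}
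If $U\in\bQ[a,b,h,e]$ is homogeneous of weight between $2$ and $7$, then $r_{15}\notin UR'$.
\end{proposition}

\begin{proof}
Suppose that $r_{15}=UV$ in $R'$. Rewriting preserves divisibility by $a$ and by $b$. Since $r_{15}$ contains both $b^5$ and $a^5e$, the polynomial $U$ is divisible by neither $a$ nor $b$. This settles weights $2$ and $3$, and it justifies the normalizations in weights $4$, $5$ and $6$.

\smallskip\noindent\emph{Weight $4$.} We may take $U=h-ta^2$ with $t\in\bQ$. After setting $h=t$ and $a=1$, we have
\[
r_{15}=(\lambda+\mu b^2)r_9+\nu b\,r_{12}.
\]
Multiples of $r_{10}$ do not occur, as one sees from the coefficients of $e^3$ and $be^2$. Comparing the coefficients of $e$, $b^2e$, $b^5$ and $b^3$ gives
\begin{gather*}
\lambda t=110,\qquad \mu t-100\nu=-4350,\qquad 2\mu+5\nu=1227,\\
2\lambda+2\mu+(120t+310)\nu=5340t+13570.
\end{gather*}
Eliminating $\mu$ yields
\[
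5(t+40)\nu=1227t+8700,\qquad 2\lambda+5(24t+61)\nu=5340t+12343.
\]
Multiplying the last equation by $t(t+40)$, we obtain
\[
6027t^3+14426t^2+9300t+2200=0.
\]
Modulo $13$ this cubic is $8t^3+9t^2+5t+3$, which has no root in $\bF_{13}$. So it has no rational root.

\smallskip\noindent\emph{Weight $5$.} We may take $U=e+2sab$ with $s\in\bQ$. After setting $e=-2sb$ and $a=1$, we have
\[
r_{15}/b=g\cdot(r_9/b)+\mu r_{10}+\nu r_{12},
\]
where $g$ is a polynomial in $h$ and $b^2$, and $r_9/b=2(b^2+1-sh)$. Substitute $b^2=sh-1$. Only $r_{12}$ is now cubic in $h$, so $\nu=0$. The coefficients of $h^2$ and the constant terms give
\[
1227s^2+5340s+405=-\mu(90s+9),\qquad -11628-8920s=\mu(156-100s^2).
\]
Eliminating $\mu$ yields
\[
10225s^4+44500s^3+54324s^2+24480s+3456=0.
\]
Modulo $11$ this quartic is $6s^4+5s^3+6s^2+5s+2$, which has no root in $\bF_{11}$. So it has no rational root.

\smallskip\noindent\emph{Weight $6$.} We may take $U=b^2+\alpha ah+\beta a^3$ and $V=v_1b^3+v_2abh+v_3a^2e+v_4a^3b$. The first three coordinates in the basis \eqref{eq:basis} give
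\[
v_1=1227,\qquad v_2+\alpha v_1=5340,\qquad \alpha v_2=405.
\]
Hence $409\alpha^2-1780\alpha+135=0$. This polynomial is Eisenstein at $5$, so it has no rational root.

\smallskip\noindent\emph{Weight $7$.} Rescale so that
\[
U=u\,bh+\alpha\,ae+\beta\,a^2b,\qquad V=w_1h^2+w_2be+w_3ab^2+w_4a^2h+w_5a^4
\]
each have coprime integer coefficients. Then $UV=c\,r_{15}$ for some $c\in\bQ$. The $b^5$ coordinate reads $-u(5w_1+2w_2)=1227c$, so $c$ is integral at $7$. Modulo $7$, the eight coordinates in the order \eqref{eq:basis} give
\begin{align*}
u(w_1-w_2)&=c,\\
u(w_3-w_1)+5\alpha(w_1+w_2)&=6c,\\
u(w_4-w_1)+4\alpha w_2+\beta w_1&=6c,\\
u(2w_1+w_5)+\alpha(5w_1+4w_2)+\beta w_4&=3c,\\
2uw_1+\alpha w_3+\beta w_2&=4c,\\
5u(w_1+w_2)+\alpha(3w_2+5w_4)+\beta w_3&=4c,\\
\alpha w_5&=5c,\\
-uw_1+\alpha(6w_2+5w_4)+\beta w_5&=c.
\end{align*}
We work in $\bF_7$, where $(u,\alpha,\beta)\neq0$, and show that all the $w_i$ vanish. This is the desired contradiction.

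Suppose $u=0$, so that $c=0$. If $\alpha=0$ the claim is immediate. Otherwise scale so that $\alpha=1$. The seventh, second, fifth and eighth equations give
\[
w_5=0,\qquad w_1=-w_2,\qquad w_3=-\beta w_2,\qquad w_4=3w_2.
\]
The third and sixth become $(4-\beta)w_2=(4-\beta^2)w_2=0$. These force $w_2=0$.

Suppose $u\neq0$, and scale so that $u=1$. The first four equations give $c=w_1-w_2$ and
\begin{gather*}
w_3=2\alpha w_1+(1+2\alpha)w_2,\qquad w_4=-\beta w_1+(1+3\alpha)w_2,\\
w_5=(1+2\alpha+\beta^2)w_1+(4+3\alpha-\beta-3\alpha\beta)w_2.
\end{gather*}
The last four then say that $(w_1,w_2)$ is annihilated by the rows
\begin{align*}
\rho_1&=(2\alpha^2-2,\ \ 2\alpha^2+\alpha+4+\beta),\\
\rho_2&=(1-3\alpha\beta,\ \ \alpha^2+\alpha+2+\beta+2\alpha\beta),\\
\rho_3&=(2\alpha^2+\alpha+2+\alpha\beta^2,\ \ 3\alpha^2+4\alpha+5-\alpha\beta-3\alpha^2\beta),\\
\rho_4&=(\beta^3+\beta+5-3\alpha\beta,\ \ \alpha^2+4\alpha+1+4\beta+3\alpha\beta-\beta^2-3\alpha\beta^2).
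\end{align*}
For each $\alpha\in\bF_7$, the table lists $\det(\rho_1,\rho_2)$ and, at each of its zeros, two independent rows.
\[
\begin{array}{c|c|c|l}
\alpha&\det(\rho_1,\rho_2)&\beta&\text{independent rows}\\ \hline
0&4(\beta-2)&2&\rho_1=(5,6),\ \rho_3=(2,5)\\ \hline
1&3\beta(\beta-5)&0&\rho_2=(1,4),\ \rho_3=(5,5)\\
&&5&\rho_1=(0,5),\ \rho_3=(2,6)\\ \hline
2&-(\beta-3)(\beta-5)&3&\rho_1=(6,3),\ \rho_3=(2,4)\\
&&5&\rho_1=(6,5),\ \rho_3=(6,4)\\ \hline
3&2(\beta-3)(\beta-4)&3&\rho_1=(2,0),\ \rho_3=(1,3)\\
&&4&\rho_1=(2,1),\ \rho_3=(1,1)\\ \hline
4&-2(\beta-3)(\beta-4)&3&\rho_1=(2,1),\ \rho_3=(4,4)\\
&&4&\rho_1=(2,2),\ \rho_3=(4,1)\\ \hline
5&\beta(\beta-2)&0&\rho_1=(6,3),\ \rho_3=(1,2)\\
&&2&\rho_1=(6,5),\ \rho_3=(0,3)\\ \hline
6&-3(\beta-2)^2&2&\rho_3=(6,0),\ \rho_4=(0,1)
\end{array}
\]
Hence $w_1=w_2=0$, and all the $w_i$ vanish.
\end{proof}

\subsection{Nonnegative curvature does not imply a double soul}

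\begin{proof}[Proof of Theorem \ref{thm:nosplit}]
By Lemma \ref{lem:low}, a split minimal relation of $H^*(X;\bQ)$ must have weight $15$. Since $15$ is odd, a term $AA'$ as in Definition \ref{def:split} must vanish, so the relation is a product. One of its factors has weight at most $7$. By Proposition \ref{prop:ring}, $\theta$ takes this factor to a multiple of a polynomial $U$ with rational coefficients. Thus $r_{15}\in U(R'\otimes\bC)$. This is a linear condition defined over $\bQ$, so $r_{15}\in UR'$. That contradicts Proposition \ref{prop:top}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The ring $H^*(X^k;\bQ)$ is a complete intersection with generators in degrees $8$, $12$, $16$ and $20$. Its dimension is $135^k$, which is odd. If a closed simply connected manifold with this cohomology ring were a double disk bundle, Theorem \ref{thm:obs} would provide a split minimal relation $f$.

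The space of relations of $X^k$ modulo $\fm\fa$ is the direct sum of the corresponding spaces for the $k$ factors. Choose a factor in which the component of $f$ is nonzero, and set the generators of the other factors to zero. The result is a split minimal relation of $H^*(X;\bQ)$, contradicting Theorem \ref{thm:nosplit}.

Finally, $X^k$ is a simply connected symmetric space of compact type, so it has nonnegative sectional curvature.
\end{proof}

\begin{remark}
The splitting condition is designed for spaces with cohomology in even degrees. It gives no information about manifolds that are rationally products of odd spheres, such as simply connected compact Lie groups.
\end{remark}

\begin{question}
Is the group $E_8$ a double disk bundle? Which of the other exceptional symmetric spaces are?
\end{question}

\end{document}
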